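\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\lest}{\overset{*}{\le}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}

\title[Mutual singularity at zero Lyapunov exponent]{Mutual singularity of singular spectral measures at zero Lyapunov exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 47B36; Secondary 47B80, 28A78}
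\keywords{Ergodic Schr\"odinger operator, singular continuous spectrum, density of states, limit-periodic potential, packing dimension}

\begin{abstract}
Given an ergodic family of Schr\"odinger operators on $\Z$, a theorem going back to Deift and Simon says that, on the set where the Lyapunov exponent is positive, the singular parts of the spectral measures of two independent members of the family are almost surely mutually singular. Whether the restriction on the exponent can be dropped has been an open problem. It is shown that it cannot. There are arbitrarily small limit-periodic potentials for which one nonzero singular continuous measure is absolutely continuous with respect to the spectral measure of almost every operator in the hull. It is also shown that this can happen only on a very thin set: for every ergodic family, mutual singularity holds outside a nonrandom set of packing dimension zero. In particular, it holds on the whole line whenever the integrated density of states is H\"older continuous.
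\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Short summary}
Let $T$ be an invertible ergodic transformation of a standard probability space $(\Omega,\Prob)$, let $f\colon\Omega\to\R$ be bounded and measurable, and let
\begin{equation}\label{H}
 (H_\omega u)(n)=u(n+1)+u(n-1)+V_\omega(n)u(n),\qquad V_\omega(n)=f(T^n\omega),
\end{equation}
act in $\ell^2(\Z)$. Let $\mu_{\omega,n}$ be the spectral measure of the vector $\delta_n$. Every spectral measure of $H_\omega$ is absolutely continuous with respect to
$$\mu_\omega=\mu_{\omega,0}+\mu_{\omega,-1}.$$
We write $\mu_\omega^{(s)}$ for the singular part of $\mu_\omega$, $dk=\Ex\,\mu_{\omega,0}$ for the density of states measure, $k$ for its distribution function, and $\gamma(E)$ for the Lyapunov exponent. The problem settled in this paper is whether
\begin{equation}\tag{MS}\label{MS}
 \mu^{(s)}_\omega\perp\mu^{(s)}_{\omega'}\qquad\text{for $\Prob\times\Prob$-a.e. }(\omega,\omega').
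\end{equation}
We prove three things.

$\bullet$ The energies which admit a real, square-integrable Bloch wave form a set of packing dimension zero.

$\bullet$ Outside this set \eqref{MS} is always true.

$\bullet$ On this set \eqref{MS} can be false, even for almost periodic potentials.

The precise statements are as follows.

\begin{mainthm}\label{TA}
For every family \eqref{H} there is a Borel set $Z\subset\{\gamma=0\}$ of packing dimension zero with the following properties.
\begin{enumerate}
\item[(i)] If $\rho$ is a singular measure and $\rho(Z)=0$, then $\mu_\omega\perp\rho$ for a.e.\ $\omega$.
\item[(ii)] For a.e.\ $(\omega,\omega')$ the restrictions of $\mu_\omega^{(s)}$ and $\mu_{\omega'}^{(s)}$ to $\R\setminus Z$ are mutually singular.
\item[(iii)] If $dk(Z)=0$, in particular if $k$ is H\"older continuous, then \eqref{MS} holds and $\mu_\omega^{(s)}\perp dk$ for a.e.\ $\omega$.
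\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{TB}
For every $\lambda\in(0,1]$ there are a limit-periodic potential $V\colon\Z\to[0,2\lambda]$ and a nonzero singular continuous measure $\nu$ such that $\nu\ll\mu_\omega$ for a.e.\ point $\omega$ of the hull of $V$, with respect to Haar measure. Thus for a.e.\ pair $(\omega,\omega')$ the measures $\mu^{(s)}_\omega$ and $\mu^{(s)}_{\omega'}$ are not mutually singular.
\end{mainthm}

\subsection{Introduction}
A fixed energy is almost surely not an eigenvalue of $H_\omega$, so the point parts of $\mu_\omega$ and $\mu_{\omega'}$ are almost surely mutually singular. Deift and Simon \cite{DS} extended this observation to singular continuous spectrum. They showed that a fixed $E$ with $\gamma(E)>0$ almost surely lies outside the set where the Poisson integral of $\mu_\omega$ is unbounded. By Fubini's theorem this gives \eqref{MS} on the set $\{\gamma>0\}$. Marx \cite{Ma} gave a detailed proof and extended the result to Jacobi matrices, again on the set $\{\gamma>0\}$.

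The unrestricted statement was used by Gordon, Jitomirskaya, Last and Simon \cite{GJLS} to exclude eigenvalues of the critical almost Mathieu operator. This left a gap in their argument, and their conclusion was later proved by other methods \cite{AJM,J}. The statement \eqref{MS} itself remained undecided. Simon \cite[Section 9]{S2} writes that for $\gamma=0$ it ``is still open although many expect that it is true''.

Theorem \ref{TB} shows that the expectation is wrong, and Theorem \ref{TA} shows that it is right up to dimension zero. For example, the spectrum of the Fibonacci Hamiltonian is a null set on which $\gamma$ vanishes \cite{Su}, so \cite{DS,Ma} give no information about it. Its integrated density of states is H\"older continuous at every coupling \cite{DG}, so Theorem \ref{TA}(iii) applies.

We keep the scheme of \cite{DS}: first fix the energy, then average over $\omega$. If $\mu_\omega$ is not almost surely singular to a fixed singular measure $\rho$, then its density with respect to $\rho$ gives, for a set of energies of positive $\rho$-measure, a \emph{real} solution $u$ of $H_\omega u=Eu$ such that $u^2$ is stationary and integrable. Complex solutions of this kind exist almost everywhere on the absolutely continuous spectrum \cite{DS}. Real ones turn out to be much more rigid. We show that five of them cannot be close to each other if their energies are at comparable mutual distances (Lemma \ref{five}). The proof passes to a scaling limit of their Wronskians. Scaling limits of this type were used on the absolutely continuous spectrum by Avila, Last and Simon \cite{ALS}, where the result is the sine kernel. In our situation the limit has to be a piecewise linear path which cannot exist.

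Lemma \ref{five} leaves room for sets of energies which split repeatedly into two much smaller clusters. Such sets arise when a block is joined to its mirror image by a weak link, the result is joined to its mirror image by a much weaker link, and so on. Hierarchical potentials with singular continuous spectrum were studied by Kunz, Livi and S\"ut\H o \cite{KLS}. The construction closest to ours is the ``all-resonant model'' of Tu, Li and Das Sarma \cite[Section III\,A]{TLD}, who show that this doubling produces eigenvectors with nearly equal weights on all sites. Their links are hopping amplitudes which tend to zero, so their operator is not of the form \eqref{H}. For Theorem \ref{TB} the links have to be made from a bounded potential, and for almost periodicity they have to be weakened by large factors through uniformly small changes of that potential. We achieve this by placing a slightly detuned copy of an earlier block inside each link (Lemma \ref{link}).

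\section{Preliminaries}

\subsection{Notation}
Measures on $\R$ are finite Borel measures. \emph{Singular}, without qualification, refers to Lebesgue measure. A \emph{solution} at energy $E$ is a real sequence satisfying $u(n+1)+u(n-1)+V(n)u(n)=Eu(n)$, and its \emph{data} at $n$ is the column vector $(u(n),u(n-1))$.

For a bounded potential $V$, the spectral measure of $\delta_n$ is denoted by $\mu_{V,n}$. If uniformly bounded potentials converge pointwise to $V$, then their spectral measures converge weakly to $\mu_{V,n}$, because the moments converge. The same is true for Dirichlet restrictions to intervals which exhaust $\Z$.

\subsection{The matrix measure $\mathbf M_\omega$}
Let $\mathbf M_\omega$ be the $2\times2$ matrix spectral measure of the pair $(\delta_0,\delta_{-1})$. It is real, symmetric and nonnegative, and its trace is $\mu_\omega$. Since $\delta_1=(H_\omega-V_\omega(0))\delta_0-\delta_{-1}$,
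\begin{equation}\label{cov}
 d\mathbf M_{T\omega}(E)=A_E(\omega)\,d\mathbf M_\omega(E)\,A_E(\omega)^\top,\qquad A_E(\omega)=\mat{E-f(\omega)}{-1}{1}{0}.
\end{equation}
We use two known results. The first is the simplicity of the singular spectrum, due to Kac and Gilbert; for Jacobi matrices see \cite{S1}.

\begin{thm}\label{kac}
The matrix $d\mathbf M_\omega/d\mu_\omega$ has rank one at $\mu_\omega^{(s)}$-a.e.\ point.
\end{thm}

The second is that $dk$ has no atoms \cite{DeS}.

\subsection{Ergodic theorems}
Let $0\le g\in L^1(\Omega)$. Birkhoff's theorem, applied to $T$ and $T^{-1}$, implies that $g(T^n\omega)=o(|n|)$ almost surely. The maximal ergodic theorem gives
\begin{equation}\label{max}
 \Prob\Big\{\sup_{N\ge1}\frac1N\sum_{|n|\le N}g(T^n\omega)>t\Big\}\le\frac{C\,\Ex g}{t}.
\end{equation}

\subsection{Packing dimension}
A set has packing dimension zero if and only if, for every $\eps>0$, it can be covered by countably many bounded sets of upper box dimension at most $\eps$ \cite[Chapter 5]{Mat}. These sets can be taken closed, so such a set lies in a Borel set of packing dimension zero. Its Hausdorff dimension is also zero, so it is a null set for every measure with a H\"older continuous distribution function.

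\section{The set $\cB$ of real Bloch energies}

\subsection{Definition}
\begin{defn}
A \emph{Bloch pair} $(E,F)$ consists of a real number $E$ and a nonzero integrable function $F$ on $\Omega$, whose values are real nonnegative symmetric $2\times2$ matrices of rank at most one, such that
$$F(T\omega)=A_E(\omega)F(\omega)A_E(\omega)^\top\quad\text{a.s.}$$
The set of energies $E$ which occur in Bloch pairs is denoted by $\cB$.
\end{defn}

The Bloch pairs form a separable metric space, as a subset of $\R\times L^1$. For a Bloch pair and a.e.\ $\omega$, write $F(\omega)=vv^\top$ and let $u$ be the solution with data $v$ at $0$. We call $u$, which is defined up to sign, the \emph{associated solution}. It satisfies
\begin{equation}\label{assoc}
 u(n)^2=F_{11}(T^n\omega),\qquad n\in\Z.
\end{equation}
Since $F_{22}\circ T=F_{11}$, we have $\Ex F_{11}>0$. Also $u(n)^2=o(|n|)$. If $\gamma(E)>0$, then by the Oseledets theorem almost surely every nonzero solution grows exponentially in at least one direction. Hence
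\begin{equation}\label{Bzero}
 \cB\subset\{\gamma=0\}.
\end{equation}

\subsection{Five energies}
The next lemma concerns a single potential.

\begin{lemma}\label{five}
For $p=1,2,\ldots$ and $i=1,\ldots,5$ let $u^p_i$ be a solution at energy $E^p_i$, and let $h_p=\max_{i,j}|E_i^p-E_j^p|>0$. Suppose there is a real sequence $u$ such that
\begin{enumerate}
\item[(a)] $N^{-1}\sum_{n=0}^{N-1}u(\pm n)^2\to1$ as $N\to\infty$, for both signs;
\item[(b)] $u_i^p(n)\to u(n)$ as $p\to\infty$, for all $i$ and $n$;
\item[(c)] $\sup_{N\ge1}N^{-1}\sum_{|n|\le N}|u_i^p(n)^2-u(n)^2|\to0$ as $p\to\infty$, for all $i$;
\item[(d)] $u_i^p(n)^2=o(|n|)$ as $|n|\to\infty$, for all $i$ and $p$.
\end{enumerate}
Then $h_p^{-1}\min_{i\ne j}|E_i^p-E_j^p|\to0$.
\end{lemma}

\begin{proof}
Assume the contrary. Along a subsequence, $\theta_i^p=(E_i^p-E_1^p)/h_p$ converges to $\theta_i$, where $\theta_1,\ldots,\theta_5$ are distinct and $\max|\theta_i-\theta_j|=1$.

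We work in the exterior algebra of $\R^5$, with $(x\wedge y)_{ij}=x_iy_j-x_jy_i$ and with $\|\cdot\|$ the maximum of the moduli of the coordinates. Let $\mathbf u^p=(u_1^p,\ldots,u_5^p)$ and
$$W^p(n)=h_p^{-1}\,\mathbf u^p(n)\wedge\mathbf u^p(n-1).$$
Then
\begin{gather}
 W_{ij}^p(n+1)-W^p_{ij}(n)=(\theta_i^p-\theta_j^p)\,u_i^p(n)u_j^p(n),\label{W1}\\
 W^p(n)\wedge\mathbf u^p(n)=0.\label{W2}
\end{gather}

(A) \emph{Choice of scale.} Let $g_p(N)=N^{-1}\max_{|n|\le N}\|W^p(n)\|$. By (d), $g_p(N)\to0$ as $N\to\infty$. By \eqref{W1} and (b),
$$\lim_{p\to\infty}\|W^p(N)-W^p(-N)\|=\sum_{n=-N}^{N-1}u(n)^2.$$
So (a) gives $\liminf_p g_p(N)>1/2$ for every large $N$. Therefore, for large $p$ there is a largest integer $L_p$ with $g_p(L_p)\ge1/2$, and $L_p\to\infty$. The functions $w^p(s)=L_p^{-1}W^p(\lfloor sL_p\rfloor)$ satisfy
\begin{equation}\label{wp}
 \sup_{|s|\le1}\|w^p(s)\|\ge\tfrac12,\qquad \|w^p(s)\|\le\tfrac12\big(\max(1,|s|)+L_p^{-1}\big).
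\end{equation}

(B) \emph{The limit.} Let $\sigma^p(n)\in\{\pm1\}^5$ be the vector of signs of $\mathbf u^p(n)$, and let
$$e_p(n)=\big\|\mathbf u^p(n)-|u(n)|\,\sigma^p(n)\big\|.$$
Then $e_p(n)^2\le\max_i|u_i^p(n)^2-u(n)^2|$. By (a), (c) and the Schwarz inequality, for every $S\ge1$,
\begin{equation}\label{err}
 L_p^{-1}\sum_{|n|\le SL_p}\big(e_p(n)^2+e_p(n)|u(n)|\big)\to0.
\end{equation}
For $\sigma\in\{\pm1\}^5$, let $\pi_\sigma^p$ be the locally finite measure which puts mass $u(n)^2/L_p$ at $n/L_p$ for every $n$ with $\sigma^p(n)=\sigma$. By (a), $\sum_\sigma\pi^p_\sigma$ converges vaguely to Lebesgue measure. Passing to a subsequence, we may assume that $w^p(0)$ converges and that
$$\pi_\sigma^p\to q_\sigma(s)\,ds,\qquad q_\sigma\ge0,\qquad\sum_\sigma q_\sigma=1.$$
The distribution functions of the $\pi^p_\sigma$ converge locally uniformly, as the limits have no atoms. Moreover $|u_i^pu_j^p-\sigma_i^p\sigma_j^pu^2|\le e_p^2+2e_p|u|$. So by \eqref{W1} and \eqref{err}, $w^p$ converges locally uniformly to a Lipschitz function $w$ with
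\begin{equation}\label{ode}
 w_{ij}'(s)=(\theta_i-\theta_j)\sum_\sigma q_\sigma(s)\,\sigma_i\sigma_j\quad\text{a.e.}
\end{equation}
By \eqref{W2},
$$\|W^p(n)\wedge\sigma^p(n)\|\,u(n)^2\le3\|W^p(n)\|\,e_p(n)|u(n)|.$$
With \eqref{wp} and \eqref{err} this gives $\int_{-S}^S\|w^p\wedge\sigma\|\,d\pi_\sigma^p\to0$. Hence
\begin{equation}\label{constr}
 q_\sigma(s)\;w(s)\wedge\sigma=0\quad\text{a.e., for every }\sigma.
\end{equation}
Finally, by \eqref{wp},
\begin{equation}\label{growth}
 w\not\equiv0,\qquad\|w(s)\|\le\tfrac12\max(1,|s|).
\end{equation}

(C) \emph{The subspaces $P_\sigma$.} Let $P_\sigma=P_{-\sigma}$ be the space of $2$-vectors $z$ with $z\wedge\sigma=0$. If $\sigma'\ne\pm\sigma$, then $P_\sigma\cap P_{\sigma'}$ is the line spanned by $\sigma'\wedge\sigma$. Let $Y$ be the union of these lines. By \eqref{constr} and continuity, $w(s)\in\bigcup_\sigma P_\sigma$ for all $s$.

We claim that $w(s)\notin Y\setminus\{0\}$ for a.e.\ $s$. Fix $\sigma'\ne\pm\sigma$, and let $G$ be the set of $s$ for which $w(s)$ is a nonzero multiple of $\sigma'\wedge\sigma$. Choose $i\ne j$ with $\sigma_i\sigma_i'=\sigma_j\sigma_j'$. Then $w_{ij}=0$ on $G$, so $w_{ij}'=0$ a.e.\ on $G$.

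On the other hand, for a.e.\ $s\in G$, every $\sigma''$ with $q_{\sigma''}(s)>0$ lies in the span of $\sigma$ and $\sigma'$, by \eqref{constr}. Such a vector satisfies $\sigma_i''\sigma_i=\sigma_j''\sigma_j$, that is, $\sigma_i''\sigma_j''=\sigma_i\sigma_j$. So \eqref{ode} gives $w_{ij}'=\pm(\theta_i-\theta_j)\neq0$ a.e.\ on $G$. Thus $G$ is a null set, which proves the claim.

(D) \emph{The contradiction.} By (C) and \eqref{growth}, the open set $\{s:w(s)\notin Y\}$ is not empty. Let $O$ be one of its components. The distinct sets $P_\sigma\setminus Y$ are disjoint and relatively closed, so $w(O)$ lies in one of them, say $P_\sigma\setminus Y$. By \eqref{ode} and \eqref{constr},
$$w'=x\wedge\sigma\quad\text{on }O,\qquad\text{where }x_i=\theta_i\sigma_i.$$
Since $\|x\wedge\sigma\|=1$, \eqref{growth} shows that $O$ is a bounded interval $(s_1,s_2)$.

At the endpoints $w\in P_\sigma\cap Y$. So $w(s_1)=c_1\,\sigma'\wedge\sigma$ and $w(s_2)=c_2\,\sigma''\wedge\sigma$ for some sign vectors $\sigma',\sigma''$. It follows that
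$$(s_2-s_1)x+c_1\sigma'-c_2\sigma''=c\,\sigma$$
for some $c\in\R$. Multiplying the $i$th coordinate by $\sigma_i$, we see that each number $(s_2-s_1)\theta_i$ is one of the four numbers $c\pm c_1\pm c_2$. This is impossible, since the five numbers $\theta_i$ are distinct.
\end{proof}

\subsection{The dimension of $\cB$}
Five distinct real numbers will be called \emph{$\eta$-spread} if the smallest distance between them is at least $\eta$ times the largest.

\begin{lemma}\label{nbhd}
Let $\eta>0$. Every Bloch pair has a neighbourhood, in the space of Bloch pairs, whose projection to $\R$ contains no five $\eta$-spread points.
\end{lemma}

\begin{proof}
Suppose this fails for $(E,F)$. We may normalize so that $\Ex F_{11}=1$. There are Bloch pairs $(E_i^p,F_i^p)$, $i=1,\ldots,5$, with $\eta$-spread energies, such that $E_i^p\to E$ and the function $g_p=\sum_i\|F_i^p-F\|$ has $\Ex g_p\le4^{-p}$. By \eqref{max} and the Borel--Cantelli lemma, for a.e.\ $\omega$
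\begin{equation}\label{gp}
 \sup_{N\ge1}\frac1N\sum_{|n|\le N}g_p(T^n\omega)\to0.
\end{equation}
Let $u$ and $u_i^p$ be the associated solutions for the potential $V_\omega$. By \eqref{assoc} and Birkhoff's theorem, conditions (a) and (d) of Lemma \ref{five} hold almost surely. Condition (c) follows from \eqref{gp}.

Also \eqref{gp} gives $F_i^p(\omega)\to F(\omega)$. So the signs of the $u_i^p$ can be chosen so that their data at $0$ converge to the data of $u$. As $E^p_i\to E$, this gives (b). The conclusion of Lemma \ref{five} now contradicts the choice of the energies.
\end{proof}

\begin{thm}\label{dim}
The set $\cB$ has packing dimension zero.
\end{thm}

\begin{proof}
Let $0<\eta<1/2$. By Lemma \ref{nbhd} and separability, $\cB$ is a countable union of bounded sets $K$, none of which contains five $\eta$-spread points.

A subset of $K$ of diameter at most $r$ contains at most four points at mutual distances at least $\eta r$. So it is covered by four intervals of length $2\eta r$. By iteration, $K$ is covered by $4^n$ intervals of length $(2\eta)^n\operatorname{diam}K$. Hence the upper box dimension of $K$ is at most $\log4/\log(1/2\eta)$, which tends to zero with $\eta$.
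\end{proof}

\section{Mutual singularity outside the set $Z$}

\begin{proof}[Proof of Theorem \ref{TA}]
By Theorem \ref{dim} and \eqref{Bzero} there is a Borel set $Z$ of packing dimension zero with $\cB\subset Z\subset\{\gamma=0\}$.

(i) Let $I_n(E)=(E-1/n,E+1/n)$ and
$$F(\omega,E)=\lim_{n\to\infty}\frac{\mathbf M_\omega(I_n(E))}{\rho(I_n(E))},$$
with $F=0$ where there is no finite limit. This function is jointly measurable. For each $\omega$ it is the density of the part of $\mathbf M_\omega$ which is absolutely continuous with respect to $\rho$ \cite[Chapter 2]{Mat}. In particular,
$$\Ex\int\operatorname{tr}F(\omega,E)\,d\rho(E)\le2.$$

For each $\omega$ and $\rho$-a.e.\ $E$, formula \eqref{cov} gives
$$F(T\omega,E)=A_E(\omega)F(\omega,E)A_E(\omega)^\top,$$
and Theorem \ref{kac} shows that $F(\omega,E)$ has rank at most one, because $\rho$ is singular. By Fubini's theorem, for $\rho$-a.e.\ $E$ either $F(\cdot,E)=0$ almost surely, or $(E,F(\cdot,E))$ is a Bloch pair. In the second case $E\in Z$, and $\rho(Z)=0$. Applying Fubini's theorem again, we find that for a.e.\ $\omega$ the density $F(\omega,\cdot)$ vanishes $\rho$-a.e. This means that $\mu_\omega\perp\rho$.

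(ii) For each $\omega'$ apply (i) to the restriction of $\mu_{\omega'}^{(s)}$ to $\R\setminus Z$. The Lebesgue decomposition and the relation $\perp$ are Borel in the weak topology of measures, so Fubini's theorem gives the claim.

(iii) If $dk(Z)=0$, then $\Ex\mu_\omega(Z)=0$, and \eqref{MS} follows from (ii). Applying (i) to the singular part of $dk$ gives $\mu^{(s)}_\omega\perp dk$ almost surely.
\end{proof}

\section{The blocks $B_n$ and the measure $\nu$}

\subsection{Transfer matrices of palindromes}
Let $X=x_1\cdots x_N$ be a word of real numbers, of length $|X|=N$. Let $H_X$ be the $N\times N$ Schr\"odinger matrix with potential $X$, and
$$M_X=\mat{E-x_N}{-1}10\cdots\mat{E-x_1}{-1}10.$$
The matrix $M_X$ takes the data of a solution at $1$ to its data at $N+1$. The energy $E$ is an eigenvalue of $H_X$ if and only if $(M_X)_{11}=0$. By the data at a subword we mean the data at its first site.

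Reversing $X$ replaces $M_X$ by $JM_X^\top J$, where $J=\operatorname{diag}(1,-1)$. So for a palindrome
$$M_X=\mat{a_X}{-b_X}{b_X}{d_X},\qquad a_Xd_X+b_X^2=1.$$
Put
$$L(r)=\mat10r1,\qquad U(r)=\mat1{-r}01,\qquad D(\tau)=\mat{1/\tau}00\tau.$$
If $X$ is a palindrome and $a_X\ne0$, then
\begin{equation}\label{LDU}
 M_X=L(r_X)D(\tau_X)U(r_X),\qquad\tau_X=1/a_X,\quad r_X=b_X/a_X.
\end{equation}
For $M=\left(\begin{smallmatrix}a&-b\\b&d\end{smallmatrix}\right)$ we write
\begin{equation}\label{dress}
 M[t]=U(t)ML(t)=\mat{a-2bt-dt^2}{-(b+dt)}{b+dt}{d},
\end{equation}
so that $M[t][t']=M[t+t']$. Adding $t$ to the first letter of $X$ multiplies $M_X$ by $L(t)$ on the right. Adding $t$ to the last letter multiplies it by $U(t)$ on the left. The word obtained by doing both is denoted by $X^{(t)}$; its transfer matrix is $M_X[t]$.

Let $0^j$ be the word of $j$ zeros and $E=2\cosh\kappa$ with $\kappa>0$. Then
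\begin{equation}\label{free}
 \tau_{0^j}=\frac{\sinh\kappa}{\sinh((j+1)\kappa)}\le e^{-j\kappa},\qquad r_{0^j}=e^{-\kappa}-e^{-(j+1)\kappa}\tau_{0^j}.
\end{equation}
For $j'>j$ this gives
\begin{equation}\label{free2}
 0<\tau_{0^{j'}}\le e^{-(j'-j)\kappa}\tau_{0^j},\qquad|r_{0^{j'}}-r_{0^j}|\le\tau_{0^j}.
\end{equation}

\subsection{The sets $\cE_n$}
Fix $\lambda\in(0,1]$. Let $I\subset(2,3)$ be the interval of energies $E=2\cosh\kappa$ with $\lambda/2\le2\sinh\kappa\le2\lambda$. Fix an integer $\ell$ such that $e^{-\ell\kappa}\le\lambda/25$ on $I$, and put $\eps_n=2^{-n-10}$.

Let $S_0=0^\ell$, and let $S_1,S_2,\ldots$ be palindromes with letters in $[0,2]$. We call them \emph{links}. Define the \emph{blocks}
$$B_0=\lambda\ \ (\text{one letter}),\qquad B_{n+1}=B_nS_nB_n.$$
They are palindromes. The recursion splits $B_n$ into $2^{n-j}$ copies of $B_j$, separated by links. Only these copies will be counted, and the copies of $B_0$ are called \emph{wells}. Write
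$$\tau_n=\tau_{S_n},\qquad r_n=r_{S_n},\qquad N_n=M_{B_n}[r_n]=\mat{a_n}{-b_n}{b_n}{d_n}.$$
We shall construct sets $I\supset\cE_0\supset\cE_1\supset\cdots$ with the following property.

\begin{enumerate}
\item[(P$_n$)] $\cE_n$ is a union of $2^n$ disjoint compact intervals. On each of them $a_{S_n}\ne0$, the range of $a_n/\tau_n$ is $[-5,5]$, and $|d_n\tau_n|\le4\eps_n$.
\end{enumerate}

Since $b_n^2=1-a_nd_n$, this implies
\begin{equation}\label{b}
 \big||b_n|-1\big|\le20\eps_n\quad\text{on }\cE_n.
\end{equation}
For $n=0$ we have $d_0=0$, and by \eqref{free}
$$a_0=E-\lambda-2r_0=2\sinh\kappa-\lambda+2e^{-(\ell+1)\kappa}\tau_0,\qquad0<\tau_0\le\lambda/25.$$
So $a_0/\tau_0$ is less than $-5$ at one end of $I$ and greater than $5$ at the other, and $\cE_0$ exists. The condition on the next link is:

\begin{enumerate}
\item[(C$_n$)] On $\cE_n$: \ $a_{S_{n+1}}\ne0$, \ $|\tau_{n+1}|\le\eps_n|\tau_n|$, \ and $|r_{n+1}-r_n|\le2|\tau_n|$.
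\end{enumerate}

By \eqref{free2}, (C$_n$) holds if $S_n$ and $S_{n+1}$ consist of zeros and
\begin{equation}\label{zerolinks}
 |S_{n+1}|-|S_n|\ge\ell(2n+3).
\end{equation}

\begin{lemma}\label{step}
Assume {\rm(P$_n$)} and {\rm(C$_n$)}. Put
$$\delta_n=r_{n+1}-r_n,\qquad x_n=a_n-b_n\delta_n,\qquad y_n=b_n+d_n\delta_n.$$
There is a set $\cE_{n+1}\subset\cE_n$ satisfying {\rm(P$_{n+1}$)}, and on this set
\begin{equation}\label{xy}
 \big||x_n/\tau_n|-1\big|\le34\eps_n,\qquad\big||y_n|-1\big|\le28\eps_n,\qquad|d_{n+1}|\le2/|\tau_n|.
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $n$. By \eqref{LDU}, $N_{n+1}=U(\delta)\,N\,D(\tau)\,N\,L(\delta)$. Hence
$$a_{n+1}/\tau=(x/\tau)^2-y^2,\qquad d_{n+1}\tau=d^2\tau^2-b^2.$$
On $\cE_n$, (P$_n$) and \eqref{b} give the last two bounds in \eqref{xy}. They also give $|d_{n+1}\tau_{n+1}|\le2\eps_n=4\eps_{n+1}$ and $|x/\tau-a/\tau|\le2.1$.

So every interval of $\cE_n$ contains a point where $x/\tau\le-2.9$, a point where $x/\tau\ge2.9$, and a zero of $x$ between them. The function $a_{n+1}/\tau$ exceeds $7$ at the first two points and is less than $-0.9$ at the zero. The ratio $\tau/\tau_{n+1}$ has constant sign on the interval and modulus at least $2^{10}$. Therefore on each side of the zero there is a compact interval, not containing the zero, on which the range of $a_{n+1}/\tau_{n+1}$ is $[-5,5]$. These intervals form $\cE_{n+1}$.

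On $\cE_{n+1}$ we have $|(x/\tau)^2-y^2|\le5\eps$. So $\big||x/\tau|-|y|\big|\le6\eps$, which gives the first bound in \eqref{xy}.
\end{proof}

\subsection{Amplitudes in the wells}
In this subsection and the next, (C$_n$) is assumed for all $n$.

\begin{lemma}\label{amp}
Let $E\in\cE_n$, and let $u$ be the solution on $B_n$ with data $(1,r_n)$ at $B_n$. For $j\le n$, the data of $u$ at each copy of $B_j$ has the form
$$\alpha\cdot(1,\,r_j+\xi),\qquad0.9\le|\alpha|\le1.1,\quad|\xi|\le3|\tau_j|.$$
In particular, $|u(w)|\ge0.9$ at every well $w$.
\end{lemma}

\begin{proof}
We use downward induction on $j$. Let the data at a copy of $B_{j+1}=B_jS_jB_j$ be $\alpha(1,r_{j+1}+\xi)$, with $|\xi|\le3|\tau_{j+1}|\le3\eps_j|\tau_j|$. This is also the data at the first $B_j$. It equals $\alpha(1,r_j+\delta_j+\xi)$, and $|\delta_j+\xi|\le3|\tau_j|$.

By \eqref{LDU}, the data at the second $B_j$ is
$$\alpha L(r_j)D(\tau_j)N_j\binom1{\delta_j+\xi}=\alpha'\binom1{r_j+\xi'},$$
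where
$$\frac{\alpha'}\alpha=\frac{x_j-b_j\xi}{\tau_j},\qquad\xi'=\tau_j^2\,\frac{y_j+d_j\xi}{x_j-b_j\xi}.$$
By \eqref{b} and \eqref{xy}, $\big||\alpha'/\alpha|-1\big|\le40\eps_j$ and $|\xi'|\le3|\tau_j|$. Since $\sum_j40\eps_j<0.08$, all the amplitudes lie in $[0.9,1.1]$.
\end{proof}

\subsection{The measure $\nu$}
Place the word $X_n=S_nB_nS_n$ on $\Z$ so that $B_n$ begins at the site $1$. The wells of $B_n$ are then among the wells of $B_{n+1}$. Let $\mathcal W\subset\Z$ be the set of all wells.

\begin{prop}\label{nu}
Suppose $\sum_n2^{-n}|S_n|<\infty$. Suppose also that, along a subsequence, $|S_n|\to\infty$ and $X_n$ converges pointwise to a potential $V$. Then there is a nonzero singular measure $\nu$ such that
$$\mu_{V,w}\ge\nu/2\qquad\text{for all }w\in\mathcal W.$$
\end{prop}

\begin{proof}
(A) By \eqref{LDU},
\begin{equation}\label{Xn}
 M_{X_n}=L(r_n)D(\tau_n)\,N_n\,D(\tau_n)U(r_n),\qquad(M_{X_n})_{11}=a_n/\tau_n^2.
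\end{equation}
Choose a zero of $a_n$ in each interval of $\cE_n$. These zeros $E_1,\ldots,E_{2^n}$ are distinct eigenvalues of $H_{X_n}$. Let $\phi_1,\ldots,\phi_{2^n}$ be corresponding real orthonormal eigenvectors, and let $\nu_n$ be the measure with mass $\phi_i(1)^2$ at $E_i$. Its total mass is at most $1$.

The first column of $M_{S_n}$ is $\tau_n^{-1}(1,r_n)$, so the data of $\phi_i$ at $B_n$ is $\phi_i(1)(1,r_n)$. By Lemma \ref{amp}, the spectral measure of $H_{X_n}$ at any well of $B_n$ is at least $\nu_n/2$. Let $\nu$ be a weak limit point of $\nu_n$ along the given subsequence. Then $\mu_{V,w}\ge\nu/2$ for all $w\in\mathcal W$.

(B) \emph{The measure $\nu$ is not zero.} Fix $j$ with $\sum_{i\ge j}2^{-i}|S_i|\le1/4$, and let $n>j$. The number of sites of $X_n$ outside the copies of $B_j$ is
$$2|S_n|+\sum_{i=j}^{n-1}2^{n-1-i}|S_i|\le2^{n-1}.$$
At each site, $\sum_i\phi_i^2\le1$. So the sum of $\sum_i\phi_i^2$ over all sites in the copies of $B_j$ is at least $2^n-2^{n-1}$.

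The functions $r_j$ and $\tau_j$ are bounded on $\cE_j$. By Lemma \ref{amp}, the sum of $\phi_i^2$ over one copy of $B_j$ is therefore at most $C_j\phi_i(1)^2$, with $C_j$ independent of $n$ and $i$. Hence
$$2^{n-j}C_j\,\nu_n(\R)\ge2^{n-1}.$$
All the $\nu_n$ are supported in $I$, so $\nu(\R)>0$.

(C) \emph{The measure $\nu$ is singular.} Let $E\in\cE_n$ and $t=a_n/b_n$, so that $|t|\le6|\tau_n|$. Add $t$ to the letter of $X_n$ at the site $1$. In \eqref{Xn} this replaces $N_n$ by $N_nL(t)$, whose upper left entry $a_n-b_nt$ vanishes. So $E$ is an eigenvalue of the modified matrix, and it lies within $6|\tau_n|$ of the spectrum of $H_{X_n}$.

Since $|X_n|=O(2^n)$ and $|\tau_n|\le\eps_0\cdots\eps_{n-1}$ on $\cE_n$, the Lebesgue measure of $\cE_n$ tends to zero. The measure $\nu$ is supported in $\bigcap_n\cE_n$.
\end{proof}

\section{Failure of mutual singularity for limit-periodic potentials}

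\subsection{Adjustable links}
The next lemma shows that a change of size $t$ in two letters can control the strength of a link, however small $t$ is.

\begin{lemma}\label{link}
Let $m\ge1$ and $E\in\cE_m$. Let $Q$ be a palindrome with $a_Q\ne0$ and $|r_Q-r_m|\le4|\tau_m|$. Let $t>0$ satisfy
\begin{equation}\label{window}
 |\tau_m|\le10^{-3}t,\qquad|d_m|\,t\le10^{-3}.
\end{equation}
Then the palindrome $Q'=Q\,B_m^{(t)}\,Q$ has $a_{Q'}\ne0$, and
$$\frac{\tau_Q^2}{3t}\le|\tau_{Q'}|\le\frac{\tau_Q^2}{t},\qquad|r_{Q'}-r_Q|\le\tfrac32|\tau_{Q'}|.$$
\end{lemma}

\begin{proof}
Let $t'=t+r_Q-r_m$, so that $|t'/t-1|\le0.004$. Then
$$M_{Q'}=L(r_Q)D(\tau_Q)\,N_m[t']\,D(\tau_Q)U(r_Q).$$
By \eqref{dress}, the first column of $N_m[t']$ consists of
$$\tilde a=a_m-2b_mt'-d_mt'^2,\qquad\tilde b=b_m+d_mt'.$$
From (P$_m$), \eqref{b} and \eqref{window} we get $t\le|\tilde a|\le3t$ and $|\tilde b|\le3/2$. The first column of $M_{Q'}$ is
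$$\big(\tilde a/\tau_Q^2,\ \ r_Q\tilde a/\tau_Q^2+\tilde b\big).$$
Hence $\tau_{Q'}=\tau_Q^2/\tilde a$ and $r_{Q'}=r_Q+\tilde b\,\tau_{Q'}$.
\end{proof}

\subsection{Construction of the links}
Let $m_0$ be a large multiple of $24$, and let $m_k=4^km_0$. The links $S_n$ with $m_k\le n<m_{k+1}$ form \emph{stage} $k$. The sign $\lest$ marks elementary inequalities which hold for all $m\ge m_0$ once $m_0$ is large enough in terms of $\lambda$.

We prove the following statement by induction on $k$, with $m=m_k$.

\begin{enumerate}
\item[(H$_k$)] The links $S_n$, $n<4m$, are defined and have letters in $[0,2\lambda]$. Condition (C$_n$) holds for $n\le4m-2$. Moreover,
$$|S_{m-1}|\le2^{m/8},\qquad|S_n|\le2^{m/2}\ \ (m\le n<4m),$$
and $|\tau_m|\le2^{-2^{m/6}}$ on $\cE_m$.
\end{enumerate}

To begin, let $S_n$ consist of $\ell(n+1)^2$ zeros for $n<m_0$, and of $\ell(n+1)^2+2^{m_0/4}$ zeros for $m_0\le n<4m_0$. For large $m_0$, (H$_0$) follows from \eqref{free} and \eqref{zerolinks}.

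The length bounds give $|S_n|\le2^{n/2}$ for every link constructed with $n\ge m_0$. So every block constructed satisfies
\begin{equation}\label{len}
 |B_n|=2^n\Big(1+\sum_{i<n}2^{-i-1}|S_i|\Big)\le\beta\,2^n,\qquad\beta=6\ell+2.
\end{equation}

Assume (H$_k$). Put $m=m_k$, $m'=4m$ and $s=2^{m/8}$. All estimates below are made on $\cE_{m'-1}$.

(A) \emph{The admissible values of $t$.} For $E\in I$ and letters in $[0,2]$, each one-step matrix has norm at most $4$. So by \eqref{xy},
$$|d_m|\le2|a_{S_{m-1}}|\le2\cdot4^s.$$
Let $t_*=2^{-4s}$ and $q=2^{4s-2^{m/6}}$. Then $|\tau_m|\le qt_*$ and $q\lest\eps_{m'}$. Also $2^{1-s}\lest10^{-3}\lambda$. Hence every $t\in[t_*,2^{-3s}]$ satisfies \eqref{window} and $t\le\lambda$.

(B) \emph{The first link of the new stage.} Let $p=m'/6$ and
$$Q_0=S_{m'-1},\qquad Q_{i+1}=Q_i\,B_m^{(t_*)}\,Q_i\quad(0\le i<p).$$
The conditions (C$_n$) already proved give $|\tau_{Q_0}|\le|\tau_m|\le qt_*$ and $|r_{Q_0}-r_m|\le3|\tau_m|$. By induction on $i$, Lemma \ref{link} applies to every $Q_i$ and gives
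$$|\tau_{Q_{i+1}}|\le q|\tau_{Q_i}|,\qquad|\tau_{Q_i}|\le t_*q^{2^i},\qquad|r_{Q_i}-r_{Q_0}|\le|\tau_{Q_0}|.$$
Here the last inequality follows by summing a geometric series. It keeps $|r_{Q_i}-r_m|\le4|\tau_m|$, as the lemma requires.

Set $S_{m'}=Q_p$. Then (C$_{m'-1}$) holds, and $|\tau_{m'}|\le2^{-2^p}=2^{-2^{m'/6}}$.

(C) \emph{The other links.} Let $R=2^{4m'+12}$. For $m'\le n<4m'$ put
$$t_n=t_*R^{\,n-m'},\qquad S_n=Q_{p-1}\,B_m^{(t_n)}\,Q_{p-1}.$$
For $n=m'$ this agrees with (B). Since $R^{3m'}\lest2^s$, all the $t_n$ lie in $[t_*,2^{-3s}]$. For $m'\le n\le4m'-2$, Lemma \ref{link} gives
$$|\tau_{n+1}|\le\frac3R|\tau_n|\le\eps_n|\tau_n|,\qquad|r_{n+1}-r_n|\le\tfrac32\big(|\tau_n|+|\tau_{n+1}|\big)\le2|\tau_n|.$$
This is (C$_n$).

(D) \emph{Letters and lengths.} The block $B_m$ begins and ends with $\lambda$, so the only new letters are $\lambda+t_n\le2\lambda$. By (H$_k$), $|S_{m'-1}|\le2^{m'/8}$. By \eqref{len}, for $m'\le n<4m'$,
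$$|S_n|\le2^p\big(|S_{m'-1}|+|B_m|\big)\le2^{m'/6}\big(2^{m'/8}+\beta\,2^{m'/4}\big)\lest2^{m'/2}.$$
This proves (H$_{k+1}$).

\subsection{The potential $V$}
Let $V_k$ be the periodic potential whose period word, beginning at the site $1$, is $B_{m_k}S_{m_k}$.

\begin{lemma}\label{lp}
The potentials $V_k$ converge uniformly on $\Z$.
\end{lemma}

\begin{proof}
For $i\ge1$ let $\bar t_i$ be the largest value of $t$ used in stage $i$. By (A) above, $\sum_i\bar t_i<\infty$.

Fix $k\ge1$ and write $B=B_{m_k}$, $S=S_{m_k}$. Say that a word has \emph{type $B$ with error $\eta$} if, for some $j\ge0$, it differs from $B(SB)^j$ by at most $\eta$ in each letter. Define \emph{type $S$} in the same way, using $S(BS)^j$. If $X$ and $X'$ have opposite types, then $XX'X$ has the type of $X$, with the larger of the two errors. Replacing $X$ by $X^{(t)}$ increases the error by at most $t$.

The links of stage $k$ differ from $S$ in at most two letters, by at most $\bar t_k$. The links of a stage $i>k$ are built by the operation $XX'X$ from $S_{m_i-1}$ and the words $B_{m_{i-1}}^{(t)}$, where $t\le\bar t_i$ and $m_{i-1}\ge m_k$. By induction, for $m_k\le n<m_{i+1}$ the link $S_n$ has type $S$ and the block $B_{n+1}$ has type $B$, both with error $\bar t_k+\cdots+\bar t_i$.

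Thus for $i>k$ the period word of $V_i$ is within $\bar t_k+\cdots+\bar t_i$ of a power of $BS$. So $\|V_i-V_k\|_\infty\le\sum_{j\ge k}\bar t_j$, which tends to zero as $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TB}]
Let $V=\lim V_k$. This potential is limit-periodic and takes values in $[0,2\lambda]$. Its hull $\Omega$ is a compact group. The shift $T$ is uniquely ergodic on $\Omega$, and the invariant measure $\Prob$ is Haar measure.

The word $X_{m_k}$ is the restriction of $V_k$ to an interval, and $|S_{m_k}|\to\infty$. Also $\sum2^{-n}|S_n|<\infty$. So Proposition \ref{nu} applies and gives a nonzero singular measure $\nu$. The set
$$\Omega_0=\{\omega\in\Omega:\ \mu_{\omega,0}\ge\nu/2\}$$
is closed, and it contains $T^wV$ for every well $w$. By \eqref{len}, the wells make up a fraction at least $1/\beta$ of the interval $[1,|B_n|]$. The uniform measures on the orbit segments $\{T^jV:1\le j\le|B_n|\}$ converge weakly to $\Prob$. Since $\Omega_0$ is closed, $\Prob(\Omega_0)\ge1/\beta$.

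By ergodicity, for a.e.\ $\omega$ there is $n$ with $T^n\omega\in\Omega_0$. Then $\nu\le2\mu_{\omega,n}\ll\mu_\omega$. Finally,
$$dk=\Ex\mu_{\omega,0}\ge\nu/(2\beta),$$
so $\nu$ has no atoms. Thus $\nu$ is singular continuous, and $\nu\ll\mu_\omega^{(s)}$ for a.e.\ $\omega$. Two measures with this property cannot be mutually singular.
\end{proof}

\begin{rem}
By Theorem \ref{TA}(i), the measure $\nu$ is carried by $Z$. So in this example $dk(Z)>0$. Neither the set $Z$ in Theorem \ref{TA}(ii) nor the hypothesis in Theorem \ref{TA}(iii) can be omitted.
\end{rem}

\begin{rem}
There are also examples with only two values. Let every link $S_n$ consist of $\ell(n+1)^2$ zeros. By \eqref{zerolinks}, Proposition \ref{nu} applies to the resulting potential $V\in\{0,\lambda\}^\Z$. Any weak limit of the uniform measures on the orbit segments above is shift invariant and gives positive mass to the closed set $\{\mu_{\cdot,0}\ge\nu/2\}$. So does one of its ergodic components, and for that component \eqref{MS} fails.
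\end{rem}

\end{document}
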